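\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Sharp rates in the multivariate CLT]{Iterated Stein identities and sharp
rates in the multivariate central limit theorem for all norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

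\begin{abstract}
Let $W=\sum_iX_i$ be a sum of independent centered random vectors in $\R^d$ with
identity covariance. We prove that $W$ can be coupled with a standard Gaussian
vector $Z$ in such a way that
\[
\E\,c(W-Z)\leq C\sum_i\E\big[(|X_i|^2+\E|X_i|^2)\,c(X_i)\big]
\]
simultaneously for all $c$ in a cone of convex costs. The cone contains every
norm on $\R^d$ and every power $|x|^p$, $1\leq p\leq2$, of the Euclidean norm,
and $C$ is an absolute constant. In particular the third moment Berry--Esseen
bound in $1$-Wasserstein distance holds for an arbitrary norm with no logarithmic
or dimensional factor, and Rio's inequality holds in all dimensions with the same
constant. As an application we determine, up to absolute constants, the worst
$1$-Wasserstein error in the i.i.d.\ central limit theorem under a bound $\beta$
on the moment of order $2+\delta$. For all $n$, $d$, $\delta\in(0,2]$ and
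$\beta\geq2d^{1+\delta/2}$ it is $\min\{L^{1/\max(1,\delta)},L^{1/2},d^{1/2}\}$,
where $L=\beta n^{-\delta/2}$.
\end{abstract}

\maketitle

\noindent{\small{\bf Keywords.} Berry--Esseen bounds; Stein's method;
Wasserstein distances; Kantorovich potentials.}

\section{Introduction}

Throughout the paper, $X_1,\dots,X_n$ are independent, centered, square-integrable
random vectors in $\R^d$ whose sum $W=\sum_iX_i$ has covariance $I_d$, and
$Z\sim\mathcal N(0,I_d)$. The Euclidean norm is written $|\cdot|$. The letter $C$
stands for an absolute constant, which may change from line to line. The
\emph{i.i.d.\ case} is $X_i=n^{-1/2}Y_i$, where the $Y_i$ are independent copies
of a centered vector $Y$ with covariance $I_d$.

\subsection{Stein's method and transport costs}

For a continuous function $c:\R^d\to[0,\infty)$, put
\[
\cT_c(W,Z)=\inf\E\,c(W-Z),
\]
where the infimum runs over all couplings of the two laws. For $p\geq1$ the
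$p$-Wasserstein distance is $\cW_p=\cT_{|\cdot|^p}^{1/p}$. If $c$ is a norm,
$\cT_c(W,Z)$ is the supremum of $\E h(W)-\E h(Z)$ over the functions $h$ that are
$1$-Lipschitz for this norm. The generator approach of Barbour \cite{Barbour} and
G\"otze \cite{Gotze} rewrites such a difference as
\begin{equation}\label{eq:stein}
\E h(W)-\E h(Z)=\E[\Delta f_h(W)-W\cdot\nabla f_h(W)],
\end{equation}
where
\[
f_h(x)=-\int_0^1\E\big[h(\sqrt t\,x+\sqrt{1-t}\,Z)-h(Z)\big]\frac{dt}{2t}.
\]
A third moment bound would follow from a Taylor expansion if $\nabla^2f_h$ were
Lipschitz. For $d\geq2$ it need not be \cite{Raic04}. Gallou\"et, Mijoule and
Swan \cite{GMS} showed that its modulus of continuity is
$\mathcal O(r\log(1/r))$, and that this cannot be improved. To obtain a sharp
bound from \eqref{eq:stein} one therefore has to use the averaging over $W$.

\subsection{Known Berry--Esseen bounds}

Write $L_{r}=\sum_i\E|X_i|^{r}$. In dimension one the inequality
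\begin{equation}\label{eq:rio}
\cW_p(W,Z)^p\leq C_p\,L_{2+p}
\end{equation}
was proved by Rio \cite{Rio} for $1\leq p\leq2$ and by Bobkov \cite{Bobkov} for
$p>2$. General convex costs on the line are studied by Dedecker, Merlev\`ede and
Rio \cite{DMR}.

In dimension $d$, the main theorem of \cite{GMS} gives, in the i.i.d.\ case and
for $0<\delta<1$,
\begin{equation}\label{eq:gms}
\cW_1(W,Z)\leq C\Big(\sqrt d+\frac1{1-\delta}\Big)L_{2+\delta}.
\end{equation}
At $\delta=1$ it leads to the rate $\log n/\sqrt n$; see also \cite{FSX}.
Rai\v c \cite{Raic18} removed the factor $\log n$ by proving
\begin{equation}\label{eq:raic}
\cW_1(W,Z)\leq\sum_i\E\Big[|X_i|^2\min\big\{4.5,\,(11.1+0.83\log d)|X_i|\big\}\Big].
\end{equation}
According to a personal communication of Rai\v c reported in
\cite[Remark 2.1]{FSWW}, the logarithm in \eqref{eq:raic} can be removed as well.
For the distance defined by convex sets, a third moment bound with an absolute
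constant appears in a recent preprint of Ling \cite{Ling}.

For $p\geq2$, after the work of Zhai \cite{Zhai}, Eldan, Mikulincer and Zhai
\cite{EMZ} and Bonis \cite{Bonis}, Fang, Su, Wang and Wang \cite{FSWW} proved that
$\cW_p(W,Z)\leq C_p(L_4^{1/2}+L_{2+p}^{1/p})$, together with a version for general
covariance matrices. Ruan \cite{Ruan} then obtained one coupling which controls
the mean square error in every eigendirection of the covariance. These results
need at least four moments. Like \eqref{eq:gms} and \eqref{eq:raic}, they measure
the error in a Euclidean norm.

\subsection{Contribution}

For $K\geq1$, let $\cC_K$ be the set of even convex functions
$c:\R^d\to[0,\infty)$ such that $c(0)=0$, $c(tx)\leq t^2c(x)$ for all $t\geq1$ and
$x\in\R^d$, and
\begin{equation}\label{eq:smooth}
\E\,c(y+\xi)\leq c(y)+K\,\E\,c(\xi)
\end{equation}
for every $y\in\R^d$ and every centered square-integrable random vector $\xi$.
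This is a convex cone, stable under composition with linear maps. It contains the
following costs.
\begin{itemize}
\item Every norm belongs to $\cC_1$, by the triangle inequality.
\item For $1\leq p\leq2$, the costs $|x|^p$ and $\|x\|_{\ell_p}^p$ belong to
$\cC_2$. This follows from the scalar inequality
$|y+x|^p\leq|y|^p+p|y|^{p-1}\mathrm{sgn}(y)x+2|x|^p$, since $|x|^p$ is a multiple
of $\E|x\cdot Z|^p$.
\item For $2\leq q<\infty$, the cost $\|x\|_{\ell_q}^2$ belongs to $\cC_{q-1}$,
since its second derivative in a direction $v$ is at most
$2(q-1)\|v\|_{\ell_q}^2$.
\end{itemize}
For a cost $c$, define
\[
L(c)=\sum_{i=1}^n\E\big[(|X_i|^2+\E|X_i|^2)\,c(X_i)\big].
\]

\begin{thm}\label{thm:main}
For every $K\geq1$ there is a coupling of $W$ and $Z$ such that
\[
\E\,c(W-Z)\leq CK^3L(c)\qquad\text{for all }c\in\cC_K .
\]
\end{thm}

In the i.i.d.\ case we thus have, for \emph{every} norm $\|\cdot\|$ on $\R^d$,
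\[
\E\|W-Z\|\leq\frac{C}{\sqrt n}\,\E\big[(|Y|^2+d)\,\|Y\|\big],
\]
and neither the constant nor the coupling depends on the norm. The theorem is
invariant under linear changes of variables: if $W$ and $Z$ have an invertible
covariance $\Sigma$, it holds with $|X_i|$ replaced by $|\Sigma^{-1/2}X_i|$. For
$c=|\cdot|^2$ this recovers the fourth moment bound on $\cW_2$ of \cite{FSWW}, up
to the value of the constant, by a different method. The concave costs
$\|x\|^\alpha$, $0<\alpha<1$, are treated in Theorem \ref{thm:holder}.

For the Euclidean norm we obtain \eqref{eq:rio} in all dimensions, in a form that
needs only second moments.

\begin{cor}\label{cor:rio}
For $1\leq p\leq2$,
\[
\cW_p(W,Z)^p\leq C\sum_{i=1}^n\E\big[|X_i|^2\min(1,|X_i|^p)\big].
\]
In particular $\cW_1(W,Z)\leq CL_{2+\delta}$ for all $0<\delta\leq1$.
\end{cor}

The case $p=1$ removes both $\sqrt d$ and $(1-\delta)^{-1}$ from \eqref{eq:gms},
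and it contains the improvement of \eqref{eq:raic} announced by Rai\v c. To our
knowledge the case $1<p<2$ is new for $d\geq2$, as is the extension to arbitrary
norms. The range of $p$ is the largest possible one: for $p>2$ the constant in
\eqref{eq:rio} must grow with $d$ (Remark \ref{rem:range}).

The last result gives the exact order of the error in the problem considered in
\cite{GMS}, jointly in the sample size, the dimension and the moment.

\begin{thm}\label{thm:minimax}
Let $n,d\geq1$, $0<\delta\leq2$, $\beta\geq2d^{1+\delta/2}$ and
$L=\beta n^{-\delta/2}$. Let $\mathcal E$ be the supremum of $\cW_1(W,Z)$ in the
i.i.d.\ case over all centered $Y$ with covariance $I_d$ and
$\E|Y|^{2+\delta}\leq\beta$. Then
\[
C^{-1}\,\mathcal E\leq\min\big\{L^{1/\max(1,\delta)},\ L^{1/2},\ d^{1/2}\big\}
\leq C\,\mathcal E .
\]
The same holds with $\cW_p$ in place of $\cW_1$ when $1\leq p\leq\max(1,\delta)$.
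\end{thm}

By Jensen's inequality, there is no such $Y$ when $\beta<d^{1+\delta/2}$. For
$\delta=1$ and $\beta=2d^{3/2}$, the worst error is of order $d^{3/2}n^{-1/2}$ if
$n\geq d^3$, of order $d^{3/4}n^{-1/4}$ if $d\leq n\leq d^3$, and of order
$\sqrt d$ if $n\leq d$.

We have not computed the absolute constants, and we do not claim that the power
$K^3$ is optimal. Section \ref{sec:reg} states the three estimates on which the
paper rests. Section \ref{sec:BE} deduces the upper bounds from them, and Section
\ref{sec:opt} proves optimality. The three estimates are proved in Section
\ref{sec:proofs}.

\section{Averaged estimates for Stein's equation and regularity of potentials}
\label{sec:reg}

Let $C_b^\infty$ be the space of smooth functions on $\R^d$ that are bounded along
with each of their derivatives. Put $\partial_vF=v\cdot\nabla F$ and
$P_\sigma F(y)=\E F(y+\sigma Z)$. For bounded Borel $F$ we have the standard
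formulas
\begin{gather}
\partial_vP_\sigma F(y)=\sigma^{-1}\E[(v\cdot Z)F(y+\sigma Z)],\qquad
|\nabla P_\sigma F|\leq\sigma^{-1}\|F\|_\infty,\label{eq:grad}\\
P_\sigma F(y+x)=\E[\ell_{x/\sigma}(Z)F(y+\sigma Z)],\qquad
\ell_a(z)=e^{a\cdot z-|a|^2/2}.\label{eq:shift}
\end{gather}
Every $c\in\cC_K$ has at most quadratic growth and satisfies
\begin{equation}\label{eq:cost}
c(tx)\leq\max(|t|,t^2)\,c(x)\quad(t\in\R),\qquad c(x+y)\leq2c(x)+2c(y).
\end{equation}

Let $\Sigma_i$ be the covariance of $X_i$. For each $i$ take three copies
$\xi_i,\xi_i',\xi_i''$ of $X_i$, which we call the $i$-th \emph{triple}. All these
vectors are independent of each other and of $X_1,\dots,X_n$. Set
\begin{gather*}
D_i=\xi_i-\xi_i',\qquad M_i=|\xi_i|+|\xi_i'|+|\xi_i''|+(\E|X_i|^2)^{1/2},\\
B_iF(y)=F(y+\xi_i)-F(y+\xi_i')-\partial_{D_i}F(y+\xi_i'').
\end{gather*}
Note that $|D_i|\leq M_i$ and $\sum_i\E D_iD_i^T=2I_d$. The random operators $B_i$
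commute with each other, with derivatives and with $P_\sigma$. For
$J\subset\{1,\dots,n\}$ write $X_J=\sum_{j\in J}X_j$ and
$\Sigma_J=\sum_{j\in J}\Sigma_j$.

\begin{lem}\label{lem:identity}
For $F\in C_b^\infty$ and $v\in\R^d$,
\begin{equation}\label{eq:identity}
\E\big[(X_J\cdot v)F(X_J)-\partial_{\Sigma_Jv}F(X_J)\big]
=\frac12\sum_{j\in J}\E\big[(D_j\cdot v)\,B_jF(X_{J\setminus\{j\}})\big].
\end{equation}
\end{lem}

\begin{proof}
The members of a triple are independent and centered. Hence, for fixed $y$,
\begin{align*}
\E\big[(D_j\cdot v)(F(y+\xi_j)-F(y+\xi_j'))\big]&=2\,\E[(X_j\cdot v)F(y+X_j)],\\
\E\big[(D_j\cdot v)\,\partial_{D_j}F(y+\xi_j'')\big]&=2\,\E\,\partial_{\Sigma_jv}F(y+X_j).
\end{align*}
Subtract, integrate over $y=X_{J\setminus\{j\}}$ and sum over $j$.
\end{proof}

Given $h\in C_b^\infty$ and $s>0$, we use the notation
\begin{equation}\label{eq:G}
\kappa=\frac1{\sqrt{1+s^2}},\quad\sigma=\frac s{\sqrt2},\quad
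g_s(y)=h(\kappa y),\quad H_s=P_\sigma g_s,\quad G_s=P_\sigma H_s=P_sg_s .
\end{equation}
Differentiating $s\mapsto\E G_s(W)=\E h(\kappa(W+sZ))$, with $Z$ independent of
$W$, and integrating by parts in $Z$ gives
\begin{equation}\label{eq:interp}
\E h(W)-\E h(Z)=\int_0^\infty\E\big[W\cdot\nabla G_s(W)-\Delta G_s(W)\big]
\frac{s\,ds}{1+s^2}.
\end{equation}
This is \eqref{eq:stein} after the change of variable $t=\kappa^2$.

Here is the idea of the main estimate. By \eqref{eq:identity}, the expectation in
\eqref{eq:interp} is a sum of terms $\frac12\E\,\partial_{D_i}B_iG_s(W-X_i)$. For
Lipschitz $h$, their supremum norms are of order $s^{-2}$, and the divergence of
$\int ds/s$ is the logarithm of \cite{GMS}. We avoid it by applying
\eqref{eq:identity} a second time, to the derivative $\partial_{D_i}$. This
produces the double sum
\[
\sum_{i\neq j}\E\big[(D_i\cdot D_j)\,B_iB_jG_s(W-X_i-X_j)\big],
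\]
which is symmetric in $i$ and $j$. In each term we may therefore use the
regularity of $h$ on the index with the \emph{longer} increment, and sum over the
other index by Euclidean orthogonality. The test function then enters only through
$\|B_iH_s\|_\infty$, which is why the cost can be unrelated to the Euclidean
structure.

\begin{prop}\label{prop:key}
Let $h\in C_b^\infty$ and $0<\alpha\leq1$. Suppose that for each $i$ there is a
nonnegative measurable function $N_i$ of the $i$-th triple such that
\begin{equation}\label{eq:root}
\|B_iH_s\|_\infty\leq N_i\,\max(1,|D_i|/s)^{1-\alpha}\qquad\text{for all }s>0.
\end{equation}
Then
\[
|\E h(W)-\E h(Z)|\leq\frac C\alpha\sum_{i=1}^n\E[N_iM_i^2]
+\frac12\int_0^\infty|\cM(s)|\,\frac{s\,ds}{1+s^2},
\]
where
\[
\cM(s)=\sum_{i=1}^n\E\big[\one_{M_i\leq s}\,(W\cdot D_i)\,B_iG_s(W)\big].
\]
\end{prop}

To estimate $\cM(s)$ we shall write $B_i$ as an average of second derivatives. Let
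$\theta,\theta'$ be uniform on $[0,1]$, independent of each other and of
everything else. Put
\[
U_i=\theta\xi_i+(1-\theta)\xi_i'-\xi_i'',\qquad V_i=\xi_i''+\theta'U_i .
\]
Two applications of the fundamental theorem of calculus give
\begin{equation}\label{eq:second}
B_iF(y)=\E_{\theta,\theta'}\,\partial_{U_i}\partial_{D_i}F(y+V_i).
\end{equation}
Moreover $|U_i|,|V_i|\leq M_i$ and $\sum_i\E U_iU_i^T\preceq2I_d$.

When $c$ is a norm, Proposition \ref{prop:key} is all that is needed to bound
$\cT_c$. For other costs the Kantorovich dual problem involves two different
potentials. The next proposition replaces them by a single regular test function,
whose gradient is controlled by the slack in the duality.

\begin{prop}\label{prop:potential}
Let $c\in\cC_K$ and $\eta>0$. There are $h\in C_b^\infty$ and a bounded continuous
function $\Gamma\geq0$ such that, for all $x,y,z\in\R^d$,
\begin{gather}
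|h(y+x)-h(y)-\partial_xh(y)|\leq4K\,c(x),\label{eq:p1}\\
|\partial_xh(y)|\leq\Gamma(z)+12K\big(c(x)+c(y-z)\big),\label{eq:p2}\\
\cT_c(W,Z)+\E\,\Gamma(Z)\leq\E h(W)-\E h(Z)+\eta.\label{eq:p3}
\end{gather}
\end{prop}

Bounding transport costs by means of smooth test functions goes back to Rio on the
line (see \cite{Rio}). For the quadratic cost in $\R^d$ it is due to
Bo{\l}botowski and Bouchitt\'e \cite{BB}. Our construction of $h$ is a form of
Ilmanen's insertion lemma; for general moduli on normed spaces this lemma is due to
Kry\v stof \cite{Krystof}.

The third estimate bounds the cost of a Gaussian vector given by an integral. It
will control the contribution of the third cumulants.

\begin{prop}\label{prop:gauss}
Let $c\in\cC_K$ and let $(\Omega,\nu)$ be a finite measure space. Let
$x,u:\Omega\to\R^d$ and $t:\Omega\to\R$ be bounded and measurable, with
$\int uu^Td\nu\preceq I_d$. Then
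\[
\E\,c\Big(\int t\,(u\cdot Z)\,x\,d\nu\Big)\leq8K\int(t^2+|u|^2)\,c(x)\,d\nu .
\]
\end{prop}

\section{Berry--Esseen bounds for transport costs}\label{sec:BE}

We begin with Lipschitz and H\"older test functions, for which the proof is
shortest.

\begin{thm}\label{thm:holder}
Let $\|\cdot\|$ be any norm on $\R^d$ and let $0<\alpha\leq1$. If
$|h(x)-h(y)|\leq\|x-y\|^\alpha$ for all $x,y$, then
\[
|\E h(W)-\E h(Z)|\leq\frac C\alpha\,L(\|\cdot\|^\alpha).
\]
\end{thm}

\begin{proof}
Truncation and Gaussian smoothing preserve the hypothesis, so we may assume that
$h\in C_b^\infty$. The function $g_s$ satisfies the same hypothesis. Let $v\neq0$,
$e=v/|v|$ and $Z^\perp=Z-(e\cdot Z)e$. As $e\cdot Z$ is centered and independent of
$Z^\perp$, formula \eqref{eq:grad} gives
\[
|\partial_vH_s(y)|=\frac{|v|}\sigma
\Big|\E\big[(e\cdot Z)\big(g_s(y+\sigma Z)-g_s(y+\sigma Z^\perp)\big)\big]\Big|
\leq\Big(\frac{|v|}\sigma\Big)^{1-\alpha}\|v\|^\alpha,
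\]
where we used $\E|e\cdot Z|^{1+\alpha}\leq1$. Hence \eqref{eq:root} holds with
$N_i=3\|D_i\|^\alpha$. On the event $\{M_i\leq s\}$, by \eqref{eq:second} and
\eqref{eq:grad},
\[
\|B_iG_s\|_\infty\leq\frac{M_i}\sigma\|\partial_{D_i}H_s\|_\infty
\leq\frac{2M_i}s\|D_i\|^\alpha .
\]
Since $W$ is independent of the triples and $\E|W\cdot v|\leq|v|$, we get
$|\cM(s)|\leq2s^{-1}\sum_i\E[M_i^2\|D_i\|^\alpha]$. Finally, the independence
within each triple gives $\sum_i\E[M_i^2\|D_i\|^\alpha]\leq CL(\|\cdot\|^\alpha)$.
Proposition \ref{prop:key} concludes the proof.
\end{proof}

\begin{remark}
For the Euclidean norm, H\"older's inequality gives $L(|\cdot|^p)\leq2L_{2+p}$ for
every $p>0$. Theorem \ref{thm:holder} thus yields the bound
$C\alpha^{-1}L_{2+\alpha}$ for $\alpha$-H\"older test functions. The corresponding
bound in \cite[Section 3]{GMS} has an extra factor $\log n$ and a constant that
grows with $d$.
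\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We first fix $c\in\cC_K$ with $L(c)<\infty$ and bound $T=\cT_c(W,Z)$. Note that $T$
is finite, because $c$ has at most quadratic growth. Let $\eta>0$ and take
$h,\Gamma$ from Proposition \ref{prop:potential}.

\emph{Step 1: the error terms.} Write $R_xF(y)=F(y+x)-F(y)-\partial_xF(y)$. Then
\[
B_iF(y)=R_{\xi_i-\xi_i''}F(y+\xi_i'')-R_{\xi_i'-\xi_i''}F(y+\xi_i'').
\]
By \eqref{eq:p1}, $\|R_xH_s\|_\infty\leq4Kc(\kappa x)\leq4Kc(x)$. So
\eqref{eq:root} holds with $\alpha=1$ and
$N_i=16K(c(\xi_i)+c(\xi_i')+c(\xi_i''))$. By independence,
$\sum_i\E[N_iM_i^2]\leq CKL(c)$. Proposition \ref{prop:key} and \eqref{eq:p3} give
\begin{equation}\label{eq:step1}
T+\E\,\Gamma(Z)\leq\eta+CKL(c)+\frac12\int_0^\infty|\cM(s)|\frac{s\,ds}{1+s^2}.
\end{equation}

\emph{Step 2: $\cM(s)$ is a derivative of $h$ in a direction of small cost.} Fix
$s$. Let $Z_1,Z_2$ be standard Gaussian vectors, independent of each other and of
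everything else. Since $G_s=P_\sigma P_\sigma g_s$, formulas \eqref{eq:grad} and
\eqref{eq:shift} give, for fixed $u,x,y,v\in\R^d$,
\[
\partial_u\partial_xG_s(y+v)=\frac\kappa\sigma\,
\E\big[(u\cdot Z_1)\,\ell_{v/\sigma}(Z_2)\,
(\partial_xh)\big(\kappa(y+\sigma Z_1+\sigma Z_2)\big)\big].
\]
Put $\widehat W=\kappa(W+\sigma Z_1+\sigma Z_2)$, and let $\E^*$ denote integration
over the triples and $\theta,\theta'$ only. By \eqref{eq:second},
\begin{equation}\label{eq:Mphi}
\cM(s)=\frac\kappa\sigma\,\E\big[\Phi\cdot\nabla h(\widehat W)\big],\qquad
\Phi=\sum_i\E^*\big[\one_{M_i\leq s}(W\cdot D_i)\,\ell_{V_i/\sigma}(Z_2)\,
(U_i\cdot Z_1)\,D_i\big].
\end{equation}
We apply Proposition \ref{prop:gauss} conditionally on $(W,Z_2)$. The space
$\Omega$ is the disjoint union over $i$ of the events $\{M_i\leq s\}$, each with
the measure defining $\E^*$, and
\[
x=D_i,\qquad u=U_i/\sqrt2,\qquad t=\sqrt2\,(W\cdot D_i)\,\ell_{V_i/\sigma}(Z_2).
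\]
These functions are bounded on $\Omega$. On $\{M_i\leq s\}$, the mean of $t^2$ over
$(W,Z_2)$ is $2|D_i|^2e^{|V_i|^2/\sigma^2}\leq2e^2M_i^2$. Therefore
\begin{equation}\label{eq:cphi}
\E\,c(\Phi)\leq CK\sum_i\E[M_i^2c(D_i)]\leq CKL(c).
\end{equation}

\emph{Step 3: absorption.} Let $(W,Z)$ be an optimal coupling for $c$, independent
of $(Z_1,Z_2)$. The vector $\widehat Z=\kappa(Z+\sigma Z_1+\sigma Z_2)$ is standard
Gaussian, and $\E\,c(\widehat W-\widehat Z)\leq T$. For $\lambda\geq1$, use
\eqref{eq:p2} with $x=\lambda\Phi$, $y=\widehat W$ and $z=\widehat Z$. Together
with \eqref{eq:Mphi} and \eqref{eq:cphi}, this gives
\[
|\cM(s)|\leq\frac{\sqrt2}s\Big(\frac{\E\,\Gamma(Z)+12KT}\lambda+CK^2\lambda L(c)\Big).
\]
Insert this in \eqref{eq:step1}. Since
$\frac{\sqrt2}2\int_0^\infty(1+s^2)^{-1}ds\leq2$, the choice $\lambda=48K$ yields
\[
T+\E\,\Gamma(Z)\leq\eta+CK^3L(c)+\tfrac12\big(T+\E\,\Gamma(Z)\big).
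\]
Hence $T\leq2\eta+C_0K^3L(c)$ with an absolute constant $C_0$, and we let
$\eta\to0$.

\emph{Step 4: one coupling for all costs.} We use Fan's minimax theorem
\cite{Fan}: if $A$ is compact and convex, $B$ is convex, and $\Psi:A\times B\to\R$
is convex and lower semicontinuous in the first variable and concave in the second,
then $\min_A\sup_B\Psi=\sup_B\min_A\Psi$. (For quadratic costs, a similar convexity
argument is used in \cite{Harge}.) Let $A$ be the set of couplings of the two laws,
with the weak topology, let $B=\{c\in\cC_K:L(c)<\infty\}$, and let
\[
\Psi(\pi,c)=\int c(w-z)\,d\pi(w,z)-C_0K^3L(c).
\]
This function is affine in each variable and lower semicontinuous in $\pi$. Step 3
shows that $\sup_B\min_A\Psi\leq0$. So some $\pi$ satisfies $\Psi(\pi,c)\leq0$ for
all $c\in B$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rio}]
Theorem \ref{thm:main} with $c=|\cdot|^p$ gives
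\begin{equation}\label{eq:lyap}
\cW_p(W,Z)^p\leq CL_{2+p}.
\end{equation}
Let $\Lambda_p$ be the sum in the statement, and put
$\tau=\sum_i\E[|X_i|^2\one_{|X_i|>1}]\leq\Lambda_p$. Define
\[
m_i=\E[X_i\one_{|X_i|>1}],\qquad\widetilde X_i=X_i\one_{|X_i|\leq1}+m_i,\qquad
\widetilde W=\sum_i\widetilde X_i .
\]
The $\widetilde X_i$ are centered and
$\sum_i\E|\widetilde X_i|^{2+p}\leq16\Lambda_p$. Iterating \eqref{eq:smooth} gives
$\E|W-\widetilde W|^p\leq8\tau$. If $S$ is the covariance of $\widetilde W$, then
\[
I_d-S=\sum_i\big(\E[X_iX_i^T\one_{|X_i|>1}]+m_im_i^T\big)\succeq0,\qquad
\tr(I_d-S)\leq2\tau .
\]

Suppose first that $p=2$. Let $Z'\sim\mathcal N(0,I_d-S)$ be independent of the
$X_i$, so that $\E|Z'|^2\leq2\tau$. Write $Z'$ as a sum of $k$ i.i.d.\ Gaussian
vectors, apply \eqref{eq:lyap} to $\widetilde W+Z'$ and let $k\to\infty$. This
gives $\cW_2(\widetilde W+Z',Z)^2\leq C\Lambda_2$. The triangle inequality then
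gives $\cW_2(W,Z)^2\leq C\Lambda_2$.

Now let $p\in[1,2]$ be arbitrary. If $\Lambda_p\geq1/4$, then, since
$\Lambda_2\leq\Lambda_p$,
\[
\cW_p(W,Z)^p\leq\cW_2(W,Z)^p\leq C\Lambda_p^{p/2}\leq C\Lambda_p .
\]
If $\Lambda_p<1/4$, then $S\succeq I_d/2$. Applying \eqref{eq:lyap} to the vectors
$S^{-1/2}\widetilde X_i$ gives $\cW_p(S^{-1/2}\widetilde W,Z)^p\leq C\Lambda_p$.
Also
\[
\E|S^{-1/2}\widetilde W-\widetilde W|^2=\tr\big[(I_d-S^{1/2})^2\big]\leq(2\tau)^2,
\]
so $\E|S^{-1/2}\widetilde W-\widetilde W|^p\leq(2\tau)^p\leq2\tau$. The triangle
inequality again concludes. The last assertion follows from
$\min(1,|x|)\leq|x|^\delta$.
\end{proof}

\section{Optimality of the rates}\label{sec:opt}

\begin{proof}[Proof of Theorem \ref{thm:minimax}]
Put $q=\max(1,\delta)$ and keep the notation $\Lambda_p$ of the previous proof. We
have $\Lambda_q\leq L$ and $\Lambda_2\leq\min(L,d)$. Since
$\cW_p\leq\cW_q\leq\cW_2$, the upper bound on $\mathcal E$ follows from Corollary
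\ref{cor:rio}. It suffices to prove the lower bound for $p=1$.

We use lattice distributions, as in \cite[Proposition 1.2]{Zhai}. For
$1\leq k\leq d$ and $a\geq\sqrt d$, let $\mu_{k,a}$ give mass $1/(2a^2)$ to each of
$\pm ae_j$ for $j\leq k$, mass $1/(2d)$ to each of $\pm\sqrt d\,e_j$ for $j>k$, and
the remaining mass to $0$. This law is centered with covariance $I_d$. Its moment
of order $2+\delta$ is $ka^\delta+(d-k)d^{\delta/2}$, so it is admissible whenever
$ka^\delta\leq\beta/2$.

If $Y\sim\mu_{k,a}$, the first $k$ coordinates of $W$ lie in $r\mathbb Z$, where
$r=a/\sqrt n$. A standard normal variable $\gamma$, reduced modulo $r$, has density
at most $1+1/r$. Hence $\dist(\gamma,r\mathbb Z)\geq\min(1,r)/8$ with probability
at least $1/2$. In any coupling, each of the first $k$ coordinates of $W-Z$
therefore has mean absolute value at least $\min(1,r)/16$. By Jensen's inequality,
\begin{equation}\label{eq:lattice}
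\mathcal E\geq\frac{\sqrt k}{16}\min\Big(1,\frac a{\sqrt n}\Big)
\qquad\text{if }a\geq\sqrt d\text{ and }ka^\delta\leq\frac\beta2 .
\end{equation}

If $n\leq d$, take $k=d$ and $a=\sqrt d$ to get $\mathcal E\geq\sqrt d/16$. From
now on assume $n>d$. If $L\geq2$, take $a=\sqrt n$ and
$k=\min(d,\lfloor L/2\rfloor)$ to get $\mathcal E\geq\min(d,L)^{1/2}/32$. If $L<2$
and $\delta\geq1$, take $k=1$ and $a=(\beta/2)^{1/\delta}$ to get
$\mathcal E\geq L^{1/\delta}/32$.

There remains the case $L<2$, $\delta<1$. Put $\varepsilon=L/2$. Let $Y$ take each
of the values $\pm\sqrt n\,e_1$ with probability $\varepsilon/(2n)$, each of
$\pm\sqrt d\,e_1$ with probability $(1-\varepsilon)/(2d)$, each of
$\pm\sqrt d\,e_j$, $j\geq2$, with probability $1/(2d)$, and the value $0$
otherwise. It is centered with covariance $I_d$, and
$\E|Y|^{2+\delta}\leq\varepsilon n^{\delta/2}+d^{1+\delta/2}\leq\beta$. From
$1-\cos t\leq t^2/2$ we obtain
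\[
\E\cos\Big(\frac{Y\cdot e_1}{\sqrt n}\Big)\geq1-\frac xn,\qquad
x=\frac12-\varepsilon\Big(\cos1-\frac12\Big)\in\Big(0,\frac12\Big).
\]
We have $(1-x/n)^n\geq e^{-x}-x^2/n$ and $e^{-1/2}(\cos1-\frac12)>1/50$. The
$1$-Lipschitz function $w\mapsto\cos(w\cdot e_1)$ thus gives
\[
\mathcal E\geq\Big(1-\frac xn\Big)^n-e^{-1/2}\geq\frac\varepsilon{50}-\frac1{4n}.
\]
On the other hand, \eqref{eq:lattice} with $k=1$ and $a=\sqrt d$ gives
$\mathcal E\geq1/(16n)$. Hence $5\mathcal E\geq\varepsilon/50$, that is,
$\mathcal E\geq L/500$.
\end{proof}

\begin{remark}\label{rem:range}
Take $Y\sim\mu_{d,\sqrt d}$, $n\geq d$, $r=\sqrt{d/n}$ and
$c=\|\cdot\|_{\ell_q}^p$ with $p,q\geq1$. The argument leading to
\eqref{eq:lattice} gives $\cT_c(W,Z)\geq(d^{1/q}r/16)^p$, whereas $L(c)=2d\,r^p$.
So Theorem \ref{thm:main} is attained up to an absolute constant, in every
dimension, when $p=q\in[1,2]$. When $p>q$, no bound $\cT_c\leq A\,L(c)$ can hold
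with $A$ independent of $d$. The case $q=2$ shows that Corollary \ref{cor:rio} does
not extend to $p>2$. The case $q=1<p\leq2$ shows that hypothesis \eqref{eq:smooth}
cannot be dropped from Theorem \ref{thm:main}.
\end{remark}

\section{The remaining proofs}\label{sec:proofs}

The following lemma bounds the contribution of the short increments to the
right-hand side of \eqref{eq:identity}. Truncating an exchangeable pair at the
scale of the Gaussian smoothing is an idea of Bonis \cite{Bonis}. Bessel's
inequality is used in \cite{FSWW} to avoid dimensional factors, and it plays the
same role here.

\begin{lem}\label{lem:short}
Let $\sigma>0$, $0\leq\rho\leq2\sigma$, and let $I\subset[0,\rho]$ be a Borel set.
Let $F=P_\sigma F_0$ with $F_0$ bounded and Borel. For every
$J\subset\{1,\dots,n\}$ and $v\in\R^d$,
\[
\Big|\sum_{j\in J}\E\big[\one_{|D_j|\in I}\,(D_j\cdot v)\,
B_jF(X_{J\setminus\{j\}})\big]\Big|
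\leq C\|F_0\|_\infty|v|\Big(\frac\rho\sigma+\frac{\rho^2}{\sigma^3}\Big).
\]
\end{lem}

\begin{proof}
We may assume that $\|F_0\|_\infty=1$. All sums run over $J$. Put
$b_j=\one_{|D_j|\in I}(D_j\cdot v)$, so that $\sum_j\E b_j^2\leq2|v|^2$. Let
$\Xi=\sum_j\xi_j$. In the $j$-th expectation we may replace $X_{J\setminus\{j\}}$
by $\Xi-\xi_j$, which has the same law and is also independent of the $j$-th
triple. The error formula for the trapezoidal rule gives
\begin{align*}
B_jF(\Xi-\xi_j)={}&\frac12\big(\partial_{D_j}F(\Xi)+\partial_{D_j}F(\Xi-D_j)\big)
-\partial_{D_j}F(\Xi-\xi_j+\xi_j'')\\
&-\frac12\int_0^1r(1-r)\,\partial_{D_j}^3F(\Xi-rD_j)\,dr .
\end{align*}
We multiply by $b_j$, take expectations, sum over $j$, and treat the two lines
separately.

\emph{First line.} The vector $\zeta_j=b_jD_j$ is unchanged when $\xi_j$ and
$\xi_j'$ are exchanged, and this exchange turns $\Xi-D_j$ into $\Xi$. Moreover
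$\Xi-\xi_j+\xi_j''$ has the law of $\Xi$ and is independent of $\zeta_j$. The first
line therefore contributes
\[
\E\Big[\nabla F(\Xi)\cdot\sum_j(\zeta_j-\E\zeta_j)\Big].
\]
By \eqref{eq:grad} and the independence of the $\zeta_j$, its absolute value is at
most $\sigma^{-1}(\sum_j\E|\zeta_j|^2)^{1/2}\leq\sqrt2\,|v|\rho/\sigma$.

\emph{Second line.} Fix $r\in[0,1]$. Put $\tau=\sigma/\sqrt2$ and $F_1=P_\tau F_0$,
so that $F=P_\tau F_1$ and $|\nabla F_1|\leq1/\tau$. By \eqref{eq:shift},
$\partial_xF(y-rx)=\E[\ell_{-rx/\tau}(Z)\,\partial_xF_1(y+\tau Z)]$.
Differentiating twice in $r$ gives
\[
\partial_x^3F(y-rx)=\E[q(x,Z)\,\partial_xF_1(y+\tau Z)],
\]
where
\[
q(x,z)=\Big[\Big(\frac{x\cdot z}\tau+\frac{r|x|^2}{\tau^2}\Big)^2
-\frac{|x|^2}{\tau^2}\Big]\ell_{-rx/\tau}(z).
\]
The variable $q(x,Z)$ depends on $Z$ only through
$x\cdot Z\sim\mathcal N(0,|x|^2)$. By the Cauchy--Schwarz inequality,
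$\E\,q(x,Z)^2\leq C|x|^4/\sigma^4$ for $|x|\leq2\sigma$. Take $Z$ independent of
the triples and set $a_j=b_j\,q(D_j,Z)$. Then
$\sum_j\E a_j^2\leq C|v|^2\rho^4/\sigma^4$, and
\begin{equation}\label{eq:trap}
\sum_j\E\big[b_j\,\partial_{D_j}^3F(\Xi-rD_j)\big]
=\E\Big[\nabla F_1(\Xi+\tau Z)\cdot\sum_ja_jD_j\Big].
\end{equation}
For a unit vector $e$ we have $\sum_j\E(D_j\cdot e)^2\leq2$. By the
Cauchy--Schwarz inequality,
\[
\Big|\sum_j\E[a_jD_j\,|\,Z]\Big|^2\leq2\sum_j\E[a_j^2\,|\,Z].
\]
Given $Z$, the vectors $a_jD_j$ are independent, and $|a_jD_j|\leq\rho|a_j|$.
Adding their conditional variances to the last bound, we get
\[
\E\Big|\sum_ja_jD_j\Big|^2\leq(2+\rho^2)\sum_j\E a_j^2 .
\]
So \eqref{eq:trap} is at most $C|v|(1+\rho)\rho^2/\sigma^3$ in absolute value,
uniformly in $r$. The lemma follows, since $\rho^3/\sigma^3\leq4\rho/\sigma$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
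Fix $s>0$. Write $G=G_s$, $H=H_s$, $W_i=W-X_i$, $W_{ij}=W-X_i-X_j$ and
$\chi_i=\one_{|D_i|\leq s}$. Let $\beta_i$ be the right-hand side of
\eqref{eq:root}, so that $\beta_i=N_i$ when $\chi_i=1$. Since
$B_iG=P_\sigma B_iH$,
\begin{equation}\label{eq:BG}
\|B_iG\|_\infty\leq\beta_i,\qquad|\nabla B_iG|\leq\beta_i/\sigma .
\end{equation}
Apply \eqref{eq:identity} with $J=\{1,\dots,n\}$, $v=e_k$ and $F=\partial_{e_k}G$,
and sum over $k$. This gives
\[
A:=2\,\E[W\cdot\nabla G(W)-\Delta G(W)]=\sum_i\E\,\partial_{D_i}B_iG(W_i).
\]
Now condition on the $i$-th triple. On the event $\{\chi_i=1\}$, apply
\eqref{eq:identity} again, with $J=\{1,\dots,n\}\setminus\{i\}$, $v=D_i$ and
$F=B_iG$. As $\Sigma_J=I_d-\Sigma_i$, we obtain $A=A_1+A_2+A_3-\frac12A_4$, where
\begin{align*}
A_1&=\sum_i\E\big[(1-\chi_i)\,\partial_{D_i}B_iG(W_i)\big],&
A_2&=\sum_i\E\big[\chi_i\,\partial_{\Sigma_iD_i}B_iG(W_i)\big],\\
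A_3&=\sum_i\E\big[\chi_i\,(W_i\cdot D_i)\,B_iG(W_i)\big],&
A_4&=\sum_{i\neq j}\E\big[\chi_i\,(D_i\cdot D_j)\,B_iB_jG(W_{ij})\big].
\end{align*}

\emph{The terms $A_1$ and $A_2$.} The operator norm of $\Sigma_i$ is at most
$\min(1,\E|X_i|^2)\leq M_i$. Hence, by \eqref{eq:BG},
\[
|A_1|\leq\frac1\sigma\sum_i\E[(1-\chi_i)\beta_i|D_i|],\qquad
|A_2|\leq\frac1\sigma\sum_i\E[N_iM_i^2].
\]

\emph{The term $A_3$.} Since $\E|W_i\cdot v|\leq|v|$, the event $\{M_i>s\}$
contributes at most $\E[N_i|D_i|\one_{M_i>s}]\leq\E[N_iM_i^2]/s$ to the $i$-th
term. On $\{M_i\leq s\}$ we have $\chi_i=1$. There we may replace $W_i\cdot D_i$ by
$W\cdot D_i$ without changing the expectation, because $X_i$ is centered and
independent of $W_i$ and of the triples. We then replace $B_iG(W_i)$ by $B_iG(W)$.
Given the triple, the resulting error is at most
\[
\frac{N_i}\sigma\,\E\big[|W\cdot D_i|\,|X_i|\ \big|\ D_i\big]
\leq\frac{N_i}\sigma|D_i|\,(\E|X_i|^2)^{1/2}\leq\frac{N_iM_i^2}\sigma .
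\]
Thus $|A_3-\cM(s)|\leq Cs^{-1}\sum_i\E[N_iM_i^2]$.

\emph{The term $A_4$.} Split each expectation according to whether
$|D_j|\leq|D_i|$ or $|D_i|<|D_j|$.

In the first part, fix $i$, condition on the $i$-th triple, and sum over $j\neq i$.
When $\chi_i=1$, Lemma \ref{lem:short} applies with $F_0=B_iH$, $v=D_i$,
$\rho=|D_i|$ and $I=[0,\rho]$.

In the second part, fix $j$, condition on the $j$-th triple, and sum over
$i\neq j$. As $B_i$ and $B_j$ commute, Lemma \ref{lem:short} applies with
$F_0=B_jH$, $v=D_j$, $\rho=\min(|D_j|,s)$ and $I=[0,|D_j|)\cap[0,s]$.

In both cases $\rho\leq s\leq2\sigma$. Adding the two bounds,
\[
|A_4|\leq C\sum_i\E\Big[\chi_iN_i\Big(\frac{|D_i|^2}s+\frac{|D_i|^3}{s^3}\Big)
+(1-\chi_i)\,\beta_i|D_i|\Big(1+\frac1s\Big)\Big].
\]

\emph{Integration in $s$.} We have shown that
\[
|A-\cM(s)|\leq C\sum_i\E\Big[N_i\Big(\frac{M_i^2}s+\chi_i\frac{|D_i|^3}{s^3}
+(1-\chi_i)\Big(1+\frac1s\Big)\frac{|D_i|^{2-\alpha}}{s^{1-\alpha}}\Big)\Big].
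\]
Integrate the three terms in the inner parentheses against $s(1+s^2)^{-1}ds$. The
first gives $\frac\pi2M_i^2$. The second gives at most
$\int_{|D_i|}^\infty|D_i|^3s^{-2}ds=|D_i|^2$. Since $(1+s)/(1+s^2)\leq2$, the third
gives at most
$2\int_0^{|D_i|}|D_i|^{2-\alpha}s^{\alpha-1}ds=2|D_i|^2/\alpha$. The proposition
now follows from \eqref{eq:interp}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:potential}]
By Kantorovich duality \cite[Theorem 1.3]{Villani}, there are bounded continuous
functions $\varphi,\psi$ such that $\varphi(w)-\psi(z)\leq c(w-z)$ for all $w,z$
and
\begin{equation}\label{eq:dual}
\cT_c(W,Z)<\E\varphi(W)-\E\psi(Z)+\eta .
\end{equation}
Define
\[
u(y)=\sup_w\{\varphi(w)-2c(w-y)\},\qquad v(y)=\inf_z\{\psi(z)+2c(y-z)\}.
\]
By \eqref{eq:cost} we have $\varphi\leq u\leq v\leq\psi$, and $u$ is lower
semicontinuous. In this proof, $\xi$ ranges over the centered random vectors with
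finitely many values. By \eqref{eq:smooth},
\begin{equation}\label{eq:semi}
\E\,u(y+\xi)\geq u(y)-2K\,\E c(\xi),\qquad\E\,v(y+\xi)\leq v(y)+2K\,\E c(\xi).
\end{equation}

Let $\mathcal F$ be the set of real-valued lower semicontinuous functions $f\leq v$
such that $\E f(y+\xi)\geq f(y)-2K\E c(\xi)$ for all $y$ and $\xi$. Let $h$ be the
pointwise supremum of $\mathcal F$. Then $h\in\mathcal F$, and $h\geq u$ because
$u\in\mathcal F$. Fix $\xi_0$ and consider
\[
f(y)=\E h(y+\xi_0)-2K\,\E c(\xi_0).
\]
Up to a constant, $f$ is a finite average of translates of $h$. So it is lower
semicontinuous and satisfies $\E f(y+\xi)\geq f(y)-2K\E c(\xi)$. It also satisfies
$f\leq v$, by $h\leq v$ and \eqref{eq:semi}. Hence $f\in\mathcal F$, and therefore
$f\leq h$. We have obtained a bounded Borel function $h$ such that, for all
$y,z,\xi$,
\begin{equation}\label{eq:three}
|\E h(y+\xi)-h(y)|\leq2K\,\E c(\xi),\qquad
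\varphi(y)\leq h(y)\leq\psi(z)+2c(y-z).
\end{equation}

These relations are preserved when $\varphi,h,\psi$ are replaced by
$P_\varepsilon\varphi,P_\varepsilon h,P_\varepsilon\psi$. So is \eqref{eq:dual} if
$\varepsilon$ is small. We may thus assume that $h\in C_b^\infty$. Put
$\Gamma=\psi-h\geq0$. Then \eqref{eq:p3} follows from \eqref{eq:dual} and
$\varphi\leq h$.

For $0<t\leq1$, let $\xi$ equal $x$ with probability $t/(1+t)$ and $-tx$ with
probability $1/(1+t)$. Multiplying the first inequality in \eqref{eq:three} by
$(1+t)/t$ gives
\[
\Big|h(y+x)-h(y)+\frac{h(y-tx)-h(y)}t\Big|
\leq2K\Big(c(x)+\frac{c(tx)}t\Big)\leq4Kc(x).
\]
Letting $t\to0$ proves \eqref{eq:p1}. Finally, use \eqref{eq:p1} at the point $y$
with the increments $z+x-y$ and $z-y$, and then \eqref{eq:three} and
\eqref{eq:cost}:
\begin{align*}
\partial_xh(y)&\leq h(z+x)-h(z)+4K\big(c(z+x-y)+c(z-y)\big)\\
&\leq\Gamma(z)+2c(x)+8Kc(x)+12Kc(y-z).
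\end{align*}
The same bound holds for $-x$, which proves \eqref{eq:p2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
We replace the integral by a random finite sum, to which \eqref{eq:smooth} can be
applied. We may discard the set $\{u=0\}$. Put $dm=|u|^2d\nu$, $e=u/|u|$ and
$y=tx/|u|$. The vector to be estimated is $AZ$, where $A=\int ye^Tdm$. The measure
$m$ is finite and $\int|y|\,dm<\infty$. By \eqref{eq:cost},
\begin{equation}\label{eq:cy}
\int c(y)\,dm\leq\int\max(|t|\,|u|,t^2)\,c(x)\,d\nu\leq\int(t^2+|u|^2)\,c(x)\,d\nu .
\end{equation}

Let $\Pi$ be a Poisson process on $\Omega$ with intensity $m$, independent of $Z$.
In this proof, $e_j$ and $y_j$ denote the values of $e$ and $y$ at its finitely
many points, counted with multiplicity. Set
\[
Q=\sum_je_je_j^T,\qquad R=(I_d+Q)^{-1},\qquad R_j=(I_d+Q-e_je_j^T)^{-1},\qquad
\bar R=\E R .
\]
We have $\E Q\preceq I_d$. The scalar inequality $(1+q)^{-1}\geq(3-q)/4$ for
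$q\geq0$ therefore gives $\bar R\succeq I_d/2$. Also $(I_d+Q)R_je_j=b_je_j$ with
$b_j=1+e_j\cdot R_je_j\in[1,2]$, so that $R_je_j=b_jRe_j$.

The Mecke formula \cite[Chapter 4]{LP} states that, for integrable $f$,
\[
\E\sum_{\omega\in\Pi}f(\omega,\Pi-\delta_\omega)=\int\E f(\omega,\Pi)\,dm(\omega).
\]
It gives $\E\sum_jy_j(R_je_j)^T=A\bar R$. Consequently
\[
AZ=\E\Big[\sum_jb_j\gamma_jy_j\ \Big|\ Z\Big],\qquad
\gamma_j=Re_j\cdot\bar R^{-1}Z .
\]
Given $\Pi$, the vector $(\gamma_j)$ is centered Gaussian. Its covariance is at
most the identity, because for real numbers $r_j$
\[
\Big|\bar R^{-1}R\sum_jr_je_j\Big|^2\leq4\,\|RQR\|_{op}\sum_jr_j^2\leq\sum_jr_j^2 .
\]
Here we used $q/(1+q)^2\leq1/4$. By adding a conditionally independent centered
Gaussian vector, we can therefore turn $(\gamma_j)$ into a vector $(\gamma_j')$
which is standard Gaussian given $\Pi$. We apply Jensen's inequality twice, and
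then \eqref{eq:smooth} repeatedly, conditionally on $\Pi$:
\[
\E\,c(AZ)\leq\E\,c\Big(\sum_jb_j\gamma_j'y_j\Big)
\leq K\,\E\sum_jc(b_j\gamma_j'y_j)\leq8K\,\E\sum_jc(y_j)=8K\int c(y)\,dm .
\]
The third inequality uses \eqref{eq:cost}, $b_j\leq2$ and
$\E\max(|\gamma|,\gamma^2)\leq2$ for a standard normal $\gamma$. Together with
\eqref{eq:cy}, this proves the proposition.
\end{proof}

\end{document}
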